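\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\arc}[1]{\overset{#1}{\frown}}
\newcommand{\dn}{{\downarrow}}

\begin{document}

\title[Two-sided induction principle and theta correspondence]{Two-sided induction principle and the explicit symplectic-orthogonal theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local theta correspondence for $(O(p,q),Sp(2n,\R))$ with $p+q$ even has been known in terms of Langlands parameters in special ranges, such as $p+q\in\{2n,2n+2\}$ and $p+q=4$. We determine it for all such $p,q,n$ and all irreducible admissible representations. We first prove a converse to Fan's explicit induction principle. We then give an elementary procedure which computes the first occurrence and the parameters of the lifts. The main tool is the compatibility of theta lifting with translation functors.
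\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Howe \cite{Ho} attaches to a real reductive dual pair a bijection between subsets of the admissible duals of its two members. One wants to know these subsets, and the bijection, in terms of Langlands parameters. This is known for complex pairs and pairs of type II \cite{Mo89,AB,LPTZ}. For $(O(p,q),Sp(2n,\R))$ with $p+q$ even, M\oe glin and Paul \cite{Mo89,Pa} settled the cases $p+q\in\{2n,2n+2\}$, and Li \cite{Li} lifted sufficiently regular discrete series. Fan \cite{Fan} showed how a given nonzero lift to the larger member changes further up the Witt tower, and computed all lifts for $p+q=4$.

Since then, the problem has been solved for $p$-adic symplectic-orthogonal and unitary pairs by Atobe--Gan \cite{AG} and Baki\'c--Hanzer \cite{BH}. Over $\R$, Atobe \cite{At} and Ichino \cite{Ic} treated tempered representations of unitary groups. For recent work on Langlands--Vogan parameters of tempered lifts, and on $K$-types of minimal degree, see \cite{LWZ} and \cite{GW}. To our knowledge, the real symplectic-orthogonal problem in arbitrary rank has remained open, even for tempered representations.

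This paper solves it for all representations when $p+q$ is even. Odd $p+q$ and the other real pairs of type I are not treated.

\subsection{Description of the problem}

We use the normalization of the correspondence in \cite{Pa,Fan}, and the Langlands parameters used there: $\pi(\lambda_d,\Psi,\mu,\nu,\varepsilon,\kappa)$ for $Sp(2n,\R)$, and $\pi_\zeta(\lambda_d,\xi,\Psi,\mu,\nu,\varepsilon,\kappa)$ for $O(p,q)$. Let $\cR(G)$ be the admissible dual of $G$. Throughout, $p+q=2m$, the difference $p-q$ is fixed, and $\chi=\sgn^{(p-q)/2}$. Put $\chi_G=\chi$ if $G$ is symplectic and $\chi_G=1$ if $G$ is orthogonal.

Call the orthogonal member the \emph{smaller} one if $m\leqslant n$, and the symplectic member otherwise. The \emph{level} $k\geqslant0$ of the pair is $n-m$ in the first case and $m-n-1$ in the second. Write $H$ for the smaller member, $G_k$ for its partner of level $k$, and $\theta^k(\pi)$ for the theta lift of $\pi\in\cR(H)$ to $G_k$. The lift is $0$ if $G_k$ does not exist. Every corresponding pair has the form $(\pi,\theta^k(\pi))$, so the problem is to compute all $\theta^k$.

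We record a parameter, without $\zeta$ and $\xi$, as a \emph{diagram}. It consists of sign strings and a multiset of blocks.
\begin{itemize}
\item \emph{Sign strings.} For a symplectic group write $\Psi=\{x_i\pm x_j\mid i<j\}\cup\{2x_i\}$. Give $x_i$ the sign $+$ if it is a coordinate vector $\be_l$, and $-$ if it is $-\be_l$. For an orthogonal group write $\Psi=\{x_i\pm x_j\mid i<j\}$ up to conjugacy, each $x_i$ being a coordinate vector. Give $x_i$ the sign $+$ or $-$ according as it belongs to the first or second part of $\lambda_d$. For $a\geqslant0$, let $S_a$ be the string of signs of the $x_i$ with $\langle\lambda_d,x_i\rangle=a$, in order of increasing $i$. Each $S_a$ is alternating.
\item \emph{Blocks.} Take $\operatorname{Re}\nu_i,\operatorname{Re}\kappa_j\geqslant0$. A pair $(\mu_i,\nu_i)=(x-y,x+y)$ with $\mu_i>0$ gives the block $[x,y]$, a relative discrete series of $GL(2,\R)$. A pair $(\varepsilon_j,\kappa_j)$ gives a character of $\R^\times$, which we write as $r_x$ or $\sgn\,r_x$, where
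\[
r_x=\chi_G|\cdot|^x,\qquad x=\kappa_j.
\]
A pair $(\mu_i,\nu_i)=(0,2x)$ gives the \emph{two} blocks $r_x$ and $\sgn\,r_x$, and $[x,x]$ is shorthand for these two.
\end{itemize}
The last convention absorbs the ``possible modification'' of \cite{Fan}. A diagram determines a representation of $Sp(2n,\R)$, and a representation of $O(p,q)$ up to $\otimes\det$. Lifts $\theta^k(\pi)$ to an orthogonal group have $\zeta=\xi=1$, so their diagrams determine them.

\subsection{Two-sided induction principle}

\begin{thm}\label{thm:ind}
Let $0\leqslant k\leqslant N$ and $\pi\in\cR(H)$ with $\theta^N(\pi)\neq0$. Then $\theta^k(\pi)\neq0$ if and only if the diagram of $\theta^N(\pi)$ has the blocks $r_{k+1},\dots,r_N$. In that case, deleting one copy of each gives the diagram of $\theta^k(\pi)$.
\end{thm}

The ``only if'' part and the formula are \cite[Th.~1.1]{Fan}. The converse is new. It shows that a single lift in the stable range determines all $\theta^k(\pi)$, including their vanishing.

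\subsection{Explicit theta correspondence for all even $p+q$}

A \emph{column} is a sequence $(g_x)_{x\geqslant0}$ of the form
\[
g_x=\epsilon\quad(x<d),\qquad g_x=[x,y_x]\quad(d\leqslant x<e),\qquad g_x=r_x\quad(x\geqslant e),
\]
with a sign $\epsilon$ and integers $0\leqslant d\leqslant e$. For $a<x$ put
\[
[x,y]\dn a=[a,y],\qquad r_x\dn a=\sgn^{x-a}r_a.
\]
The following \emph{stage $a$} changes a diagram and a column. The numbers $d$ and $e$ always refer to the current column.

\smallskip
\noindent\textbf{Step 1.} If the diagram has the block $\sgn^{e-a+1}r_a$, delete one copy and put $g_e=[e,a]$.

\smallskip
\noindent\textbf{Step 2.} Take the blocks $[a,y]$, $y<a$, that were present at the start of the stage, in order of decreasing $y$. For each, let $x\geqslant\max(a,d)$ be least such that $x=e$ or $y_x\geqslant y$. If $x>a$, replace the block by $g_x\dn a$, and then put $g_x=[x,y]$.

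\smallskip
\noindent\textbf{Step 3.} Skip this step unless $d>a$. If $S_a$ ends with $\epsilon$, add $g_d\dn a$ to the diagram and put $g_d=\epsilon$; otherwise append $\epsilon$ to $S_a$. If now $S_a$ has even length and $d>a+1$, delete the first sign of $S_a$ and put $g_{d-1}=[d-1,-a]$.

\smallskip
To \emph{sweep from $a_0$} is to perform the stages $a=a_0,a_0+1,\dots$ as long as $a<e$. The sweep stops, since $e$ increases at most once for each sign or block of the original diagram.

\begin{thm}\label{thm:main}
Let $\pi\in\cR(H)$. Sweep its diagram as follows.

(1) Let $H=Sp(2n,\R)$. Let the diagram have $n_+$ signs $+$ and $n_-$ signs $-$, and put $\delta=\frac{p-q}2-n_++n_-$. Take $d=e=|\delta|$, let $\epsilon$ be the sign of $\delta$, and sweep from $0$.

(2) Let $H=O(p,q)$ and $\theta^0(\pi)=0$. Let $z$ be the length of $S_0$. If $r_0$ is a block, delete one copy and append one sign to $S_0$, keeping it alternating. If $z$ is odd, take $d=e=2$ and let $\epsilon$ be the first sign of $S_0$. If $z$ is even, delete the first sign of $S_0$ and take $d=1$, $e=2$, $g_1=[1,0]$. Sweep from $1$.

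In both cases, in terms of the final column and for $k\geqslant0$,
\[
\theta^k(\pi)\neq0\iff k\geqslant e-1.
\]
The diagram of a nonzero $\theta^k(\pi)$ is the final diagram together with the blocks $g_d,\dots,g_k$.
\end{thm}

In the one remaining case, $H=O(p,q)$ and $\theta^0(\pi)\neq0$, Paul gives $\theta^0(\pi)$ and Fan gives all $\theta^k(\pi)$. So the correspondence is now known for all even $p+q$ and all $n$.

Let $n(\pi)$ be the least $n$ for which $\pi\in\cR(O(p,q))$ lifts to $Sp(2n,\R)$. Call $\pi$ \emph{special} if $S_0$ is nonempty or $r_0$ is a block. If $\pi$ is not special, it is known that $n(\pi)=m$.

\begin{cor}\label{cor:first}
Let $\pi\in\cR(O(p,q))$ be special. Let $h\geqslant0$ be maximal such that $S_0,\dots,S_{h-1}$ have odd length and end with the same sign $\epsilon$. Put $h'=h+1$ if $h=0$ or $S_h$ ends with $\epsilon$, and $h'=h$ otherwise. Let $l\geqslant h'$ be maximal such that the diagram has blocks
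\[
[h',y_{h'}],\ \dots,\ [l-1,y_{l-1}]\qquad\text{with}\quad -h<y_{h'}<\dots<y_{l-1},
\]
where here $r_a$ alone counts as $[a,a]$. Then $n(\pi)=m-l$ if $\zeta=\xi=1$, and $n(\pi)=m+l$ otherwise.
\end{cor}

This chain of blocks is a real counterpart of the ladders in \cite{BH}.

To prove Theorem \ref{thm:main}, we move the integral coordinates of $\pi$ far out, where the lift is easy to find. We then bring them back one unit at a time. An identity in the Weyl algebra (Proposition \ref{prop:D}) shows that $\theta^k$ follows every such move, except possibly the one from $k+1$ to $k$. Fan's theorem lets us take $k$ so large that this move never occurs. On the larger group each move is one of Vogan's wall-crossing operators, and the sweep is their composite. Theorem \ref{thm:ind} then gives the lower levels.

\section{Parametrization}

\subsection{Standard modules}\label{ss:std}

Representations of finite length are taken to be Casselman--Wallach, and $\omega$ is the smooth oscillator representation. The smooth and algebraic correspondences agree \cite{BS}. We write $\Theta(\pi)$ for the full lift. If nonzero, it has finite length and a unique irreducible quotient $\theta(\pi)$ \cite{Ho}. Normalized parabolic induction is denoted by $\times$ and $\rtimes$.

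The \emph{top} and \emph{bottom} of $[x,y]$ are $x$ and $y$. For $r_x$ and $\sgn\,r_x$ both are $x$. The \emph{exponent} of a block is the real part of their mean. The non-parity condition (F-2) of \cite[\S2]{Fan} says that no block is $[a,-a]$ with $a\in\Z$, and that all characters with top $0$ are equal. For a symplectic group these characters must be $\sgn^{n_++n_-}$.

Let $\pi$ have blocks $\tau_1,\dots,\tau_s$, in order of decreasing exponent, and limit of discrete series $\rho$. The irreducible quotients of $\tau_1\times\dots\times\tau_s\rtimes\rho$ are the irreducible submodules of $\tau_1^\vee\times\dots\times\tau_s^\vee\rtimes\rho$. They include $\pi$, and all have the diagram of $\pi$.

Call a block \emph{$k$-large} unless its top is an integer $\leqslant k$. By Speh's criterion (see \cite{Mo97}), $\tau_i\times\tau_j$ with $i<j$ is irreducible unless both the top and the bottom of $\tau_i$ exceed those of $\tau_j$ by positive integers. If it is irreducible, its factors commute. Hence \emph{in both induced modules the $k$-large blocks may be moved to the front}, keeping their relative order.

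\subsection{Known results on theta lifts}

Besides persistence in Witt towers, nonvanishing in the stable range \cite{PP}, and the correspondence of $K$-types of minimal degree \cite[Prop.~2.2, Lem.~2.3]{Fan}, we use the following.
\begin{enumerate}
\item[(K1)] \cite{Pr} The infinitesimal character of $\theta^k(\pi)$ is that of $\pi$ with $1,\dots,k$ adjoined, and also $0$ if $G_k$ is orthogonal.
\item[(K2)] \cite[Th.~1.1]{Fan} If $\theta^k(\pi)\neq0$ and $N\geqslant k$, the diagram of $\theta^N(\pi)$ is that of $\theta^k(\pi)$ with $r_{k+1},\dots,r_N$ added.
\item[(K3)] \cite[Th.~15, Th.~18, Cor.~24]{Pa}, \cite[Lem.~3.12]{Fan} Let $\pi\in\cR(O(p,q))$. Then $n(\pi)<m$ if and only if $\pi$ is special and $\zeta=\xi=1$. In this case its lowest $K$-types have minimal degree. Also, $n(\pi)>m$ if and only if $\pi$ is special and $(\zeta,\xi)\neq(1,1)$. If the infinitesimal character of $\pi$ has no zero coordinate, then $\theta^0(\pi)$ has the same diagram as $\pi$.
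\item[(K4)] \cite[Th.~A]{LM} If $\rho\in\cR(Sp(2n,\R))$ is unitary and $p,q>2n$, its full lift to $O(p,q)$ is irreducible.
\item[(K5)] \cite[\S7]{SZ} For $\sigma\in\cR(O(p,q))$ we have $n(\sigma)+n(\sigma\otimes\det)=2m$. For $\sigma\in\cR(Sp(2n,\R))$, let $M_s(\sigma)$ be the least $p'+q'$ with $p'-q'=s$ such that $\sigma$ lifts to $O(p',q')$. Let $s\neq s'$ run through a fixed class modulo $4$. Then $M_s(\sigma)+M_{s'}(\sigma)\geqslant4n+4$, with equality for at least one pair.
\end{enumerate}

\subsection{Words}\label{ss:words}

Blocks with nonintegral top are fixed and omitted from the notation. We encode the rest of a diagram by a word.

A \emph{word} $w$ is a row of $t$ letters. Each letter is a sign, a \emph{real letter} $\mathsf0$ or $\mathsf1$, or an end of an \emph{arc}. An arc joins two positions and has type $+$ or $-$. Its left end is called \emph{upper} and its right end \emph{lower}. We write $\arc\pm$ for two adjacent letters joined by an arc. A bar exchanges $+$ with $-$, and $\mathsf0$ with $\mathsf1$.

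Call $c\in\Z^t$ \emph{dominant} if $c_1\geqslant\dots\geqslant c_t\geqslant0$, and call $c_i$ the \emph{value} of the $i$th letter. The pair $(w,c)$ gives strings and blocks:
\begin{itemize}
\item the signs of value $a$ form $S_a$;
\item a real letter $\mathsf i$ of value $a$ gives $\sgn^{\mathsf i+a}r_a$;
\item an arc of type $\eta$ with values $x\geqslant y$ gives $[x,-\eta y]$.
\end{itemize}
Thus $\dn a$ lowers the value of a real letter or an upper end to $a$.

The \emph{partner} of an arc end is the other end. A sign is its own partner and has type $+$. A real letter is its own partner and has type $-$. If a letter $A$ has type $\eta$ and its partner is in position $i$, put
\[
v(A)=\eta\,(t+1-i),\qquad \hat v(A)=\eta\,c_i.
\]
For $A$ to the left of $B$, write $A\prec B$ if $A,B$ are equal signs, or if $v(A)<v(B)$ and $A,B$ are not equal real letters.

The simple roots are $\alpha_j=\be_j-\be_{j+1}$ for $j<t$, and $\alpha_t=2\be_t$ or $\be_{t-1}+\be_t$. The \emph{descents} of $w$ are as follows.
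\begin{itemize}
\item $\alpha_j$ with $j<t$ is a descent if $w_j\prec w_{j+1}$.
\item For a symplectic group, $\alpha_t$ is a descent if $w_t$ ends an arc of type $-$, or if $w_t$ is a real letter $\mathsf i$ with $\mathsf i+\frac{p-q}2+n_++n_-$ odd.
\item For an orthogonal group, $\alpha_t$ is a descent if $\alpha_{t-1}$ is one after the type of the arc ending at $w_t$, if any, is reversed.
\end{itemize}

Call $(w,c)$ \emph{standard} if no descent is orthogonal to $c$. Every diagram comes from a standard pair. To get it, combine $r_a$ and $\sgn\,r_a$ into arcs $[a,a]$ as far as possible, and give type $+$ to arcs ending at value $0$. Then order the letters of each value by decreasing $v$, except that the real letters stand together. From \emph{right to left}, the letters of value $a$ are then:
\begin{enumerate}
\item[(i)] lower ends of arcs of type $-$;
\item[(ii)] real letters, all equal;
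\item[(iii)] upper ends of the $[a,y]$, $-a<y\leqslant a$, in order of decreasing $y$;
\item[(iv)] the signs of $S_a$;
\item[(v)] lower ends of arcs of type $+$.
\end{enumerate}
For $a=0$, kinds (i) and (iii) are absent. The standard pair is unique, with one exception: for an orthogonal group, the type of an arc ending at $w_t$ is immaterial if $c_t=0$. This does not arise for special representations, whose last letter is a sign or a real letter.

In a standard pair, let $A$ have a larger value than $C$. Then
\begin{equation}\label{eq:prec}
A\prec C\iff
\begin{array}{l}
A,C\text{ are equal signs, or}\\
\hat v(A)<\hat v(C)\text{ and }A,C\text{ are not equal real letters.}
\end{array}
\end{equation}
Indeed, if $\hat v(A)=\hat v(C)$, the two partners have the same value, and the order just described gives $v(A)>v(C)$.

\subsection{Translation functors}

Let $U$ be the complexified defining module of $G$. Normalize the Casimir element $\mathrm{Cas}$ to act by $|\lambda|^2-|\rho_G|^2$ at infinitesimal character $\lambda$. On $M\otimes U$ put
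\[
X=\tfrac12(\mathrm{Cas}_{M\otimes U}-\mathrm{Cas}_M\otimes1).
\]
For $M$ of finite length, let $F_zM$ be the generalized $z$-eigenspace of $X$. Self-duality of $U$ gives
\begin{equation}\label{eq:adj}
\Hom_G(M\otimes U,M')\cong\Hom_G(M,M'\otimes U).
\end{equation}
Since $G$-maps commute with $\mathrm{Cas}$, composition with $X$ on the left side corresponds to composition with $-X$ on the right side. Hence the exact functors $F_z$ and $F_{-z}$ are biadjoint. For an integer $x\geqslant1$ put $E_x=F_{1/2-x}$. This functor lowers a coordinate of the infinitesimal character from $x$ to $x-1$.

The next proposition states standard results of Speh and Vogan in the language of words. The dictionary is in Appendix \ref{app:wall}.

\begin{prop}\label{prop:vogan}
Each word $w$ has a coherent family of virtual representations $\cL_w(c)$, $c\in\Z^t$, with these properties.

(1) For $z\in\frac12+\Z$, $F_z\cL_w(c)$ is the sum of the $\cL_w(c\pm\be_i)$ with $\pm c_i+\frac12=z$.

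(2) Let $c$ be dominant. If $(w,c)$ is not standard, then $\cL_w(c)=0$. Otherwise $\cL_w(c)$ is the direct sum of the one or two irreducible representations with diagram $(w,c)$. For $O(p,q)$ it is induced from an irreducible representation of $SO(p,q)$.

(3) Let $\alpha_j,\alpha_{j+1}$ be adjacent in the Dynkin diagram. Suppose that $\alpha_{j+1}$ is a descent of $w$ and $\alpha_j$ is not. If $c$ is dominant and orthogonal to $\alpha_{j+1}$, then
\[
\cL_w(c)+\cL_w(s_{\alpha_j}c)=\sum_{w'\in T_j(w)}\cL_{w'}(c),
\]
where $T_j(w)$ is the set of words defined in Appendix \ref{app:wall}.
\end{prop}

\begin{lem}\label{lem:rules}
Let $w$ and $j$ be as in (3).

(a) If $j+2\leqslant t$, then $T_j(w)$ is a single word. It is obtained by rewriting $ABC=w_jw_{j+1}w_{j+2}$ with one of
\begin{align*}
&\mathrm{(R1)}\quad \bar\epsilon\,\epsilon\,\epsilon\ \mapsto\ {\arc+}\,\epsilon,
&&\mathrm{(R2)}\quad \epsilon\,{\arc+}\ \mapsto\ \epsilon\,\epsilon\,\bar\epsilon,\\
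&\mathrm{(R3)}\quad \mathsf i\,\mathsf i\,\bar{\mathsf i}\ \mapsto\ \mathsf i\,{\arc-},
&&\mathrm{(R4)}\quad {\arc-}\,\mathsf i\ \mapsto\ \bar{\mathsf i}\,\mathsf i\,\mathsf i,
\end{align*}
or, if none of these applies, with
\[
\mathrm{(R0)}\quad ABC\mapsto ACB\ \text{ if }A\prec C,\qquad ABC\mapsto BAC\ \text{ otherwise.}
\]

(b) Let $G$ be symplectic, $j+1=t$, and $n_++n_-\equiv\frac{p-q}2\pmod2$. On the following final pairs of letters, $T_j$ has two values:
\[
\epsilon\,\mathsf1\mapsto\{\epsilon\,\epsilon,\ \mathsf1\,\epsilon\},\qquad
\mathsf1\,\mathsf1\mapsto\{\mathsf1\,{+},\ \mathsf1\,{-}\},\qquad
{\arc-}\mapsto\{{\arc+},\ \mathsf1\,\mathsf0\}.
\]
\end{lem}

The lemma is proved in Appendix \ref{app:wall}.

\section{Two-sided induction principle}

\subsection{Removing one block}

Let $G$ and $G'$ be the members of the pair in either order, with real defining spaces $U$ and $U'$. Put $k_G=n-m$ if $G$ is symplectic, and $k_G=m-n-1$ if $G$ is orthogonal. Thus $k_G=k$ for the larger member and $k_G=-k-1$ for the smaller one. The next lemma is an archimedean form of Kudla's argument \cite{Ku}.

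\begin{lem}\label{lem:peel}
Let $\tau$ be a block, of $GL(l,\R)$, with top $x\notin k_G-\Z_{\geqslant0}$. Let $\pi\subset\tau^\vee\rtimes\pi_0$, with $\pi\in\cR(G)$ and $\pi_0$ irreducible. If $\Theta(\pi)\neq0$, then $U'$ has Witt index at least $l$, and $\Theta(\pi)$ is a quotient of $\tau\chi\rtimes\Theta(\pi_0)$. Here $\Theta(\pi_0)$ refers to the spaces $U_0,U_0'$ obtained by removing $l$ hyperbolic planes from $U,U'$.
\end{lem}

The condition on $x$ holds for every block if $G$ is the smaller member, and for every $k$-large block if $G$ is the larger one. The block $\tau\chi$ of $G'$ has the same name as the block $\tau$ of $G$.

\begin{proof}
Let $P\subset G$ be the stabilizer of an isotropic subspace $Y$ of dimension $l$, with nilradical $\mathfrak n$. Use the mixed model $\omega=\mathcal S(\Hom(Y,U'),\omega_{U_0,U'})$. In it, $h\in GL(Y)$ acts by
\[
f(\phi)\mapsto\chi_G(\det h)\,|\det h|^{\dim U'/2}f(\phi h).
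\]
The part $\mathfrak z$ of $\mathfrak n$ that kills $Y^\perp$ acts by multiplication by the entries of the Gram matrix of $\phi$. The rest of $\mathfrak n$ acts on $f(\phi)$ through the subspace $U_0\otimes\phi(Y)$ of the Heisenberg algebra. Frobenius reciprocity gives a $P\times G'$-map
\[
T:\omega\to\tau^\vee\delta_P^{1/2}\hot\pi_0\hot\Theta(\pi),
\]
whose composite $\bar T$ with $\Theta(\pi)\to\theta(\pi)$ is nonzero. Let $\Omega$ be the open set of injective $\phi$.

We first show that $\bar T$ does not vanish on $C_c^\infty(\Omega,\omega_{U_0,U'})$. Otherwise, fix a vector of $\omega_{U_0,U'}$ and functionals on $\pi_0$ and $\theta(\pi)$. For a suitable choice we get a nonzero continuous $GL(Y)$-invariant pairing, supported outside $\Omega$, between $\mathcal S(\Hom(Y,U'))$ under right translation and
\[
\tau\chi_G|\det|^s,\qquad s=-k_G+\tfrac{l-1}2.
\]
By continuity it has finite order. If $l=1$, it is a derivative of some order $j$ at $0$. Then $x+s+j=0$, so $x=k_G-j$, which is excluded.

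If $l=2$, the pairing is not supported at $0$, because $\tau$ is irreducible of infinite dimension. So it has a nonzero leading transversal term, of some order $j$, along the locus of rank one. Locally over $\mathbb P(U')$, this locus is a product with fibre $Q\backslash GL(2,\R)$, where
$Q=\left\{\left(\begin{smallmatrix}u&*\\0&1\end{smallmatrix}\right)\right\}$.
The group $Q$ acts on the normal space $\Hom(\ker\phi,\operatorname{coker}\phi)$ by $u$, and its modulus is $|u|$. The leading term therefore gives a nonzero functional on $\tau\chi_G|\det|^s$ that transforms under $Q$ by $|u|u^{-j}$. On the coinvariants of $[x,y]$ under the upper unipotent subgroup, $\operatorname{diag}(u,1)$ with $u>0$ acts by $u^{x+1/2}$. Hence $x+\frac12+s=1-j$. Again $x=k_G-j$, which is excluded.

Now restrict $T$ to $C_c^\infty(\Omega,\omega_{U_0,U'})$. The Gram map is a submersion on $\Omega$, and $T$ is $\mathfrak z$-invariant. By Hadamard's lemma, $T$ factors through restriction to the set $\Omega_0$ of injective maps with isotropic image. So $\Omega_0$ is nonempty, and by Witt's theorem it is one $G'$-orbit.

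Fix $\phi_0\in\Omega_0$. Let $Y'$ be its image, with stabilizer $P'=GL(Y')G(U_0')N'$. In the model $\omega_{U_0,U'}=\mathcal S(\Hom(Y',U_0),\omega_{U_0,U_0'})$, the space $U_0\otimes Y'$ acts by multiplication by all linear forms. By Hadamard's lemma again, $T$ factors through
\[
f\mapsto\Phi_f,\qquad\Phi_f(g')=(\omega(g')f)(\phi_0)(0).
\]
This map is onto the compactly supported unnormalized induction of $\omega_{U_0,U_0'}$ from $G(U_0')N'$ to $G'$. Identify $GL(Y)$ with $GL(Y')$ by $\phi_0$. The two models give
\[
\Phi_{\omega(h)f}(g')=\chi(\det h)\,\delta_P^{1/2}(h)\,\delta_{P'}^{1/2}(h)\,\Phi_f(h^{-1}g').
\]
So the $GL(Y)$-coinvariants of the tensor product with $\tau\delta_P^{-1/2}$ are $\tau\chi\rtimes\omega_{U_0,U_0'}$. Passing to the maximal $\pi_0$-isotypic quotient, we obtain a $G'$-map $\tau\chi\rtimes\Theta(\pi_0)\to\Theta(\pi)$. By the first part of the proof, its composite with $\Theta(\pi)\to\theta(\pi)$ is nonzero. It is onto because $\theta(\pi)$ is the unique irreducible quotient.
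\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}}

Fix $k\geqslant0$. Say that $\sigma\in\cR(G)$ \emph{descends} if it is a lift $\theta^k$ from a smaller group, for the fixed value of $p-q$. A diagram descends if some representation with that diagram does. As in \cite{AG,BH}, we use the conservation relations to turn vanishing into nonvanishing.

\begin{prop}\label{prop:large}
A diagram descends if and only if it descends after its $k$-large blocks are deleted.
\end{prop}

\begin{proof}
It suffices to delete one $k$-large block $\tau$, with maximal exponent among such blocks. Let $\sigma_0$ have the remaining diagram. By \S\ref{ss:std}, every irreducible $\sigma\subset\tau^\vee\rtimes\sigma_0$ has the original diagram. Twisting by $\det$ if necessary, we get every representation with that diagram in this way.

If $\sigma$ descends, then so does $\sigma_0$, by Lemma \ref{lem:peel} for the larger member. Conversely, suppose that $\sigma_0$ descends.

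Let the groups of $\sigma$ and $\sigma_0$ be orthogonal, of ranks $m$ and $m_0$. Then $n(\sigma_0)\leqslant m_0-k-1$, so $n(\sigma_0\otimes\det)>m_0+k$ by (K5). Lemma \ref{lem:peel} for the smaller member gives $n(\sigma\otimes\det)>m+k$. By (K5), $n(\sigma)\leqslant m-k-1$.

Let the groups be symplectic, of ranks $n$ and $n_0$, and put $s=p-q$. Then $M_s(\sigma_0)\leqslant2n_0-2k$. For every other $s'\equiv s\pmod4$, (K5) gives $M_{s'}(\sigma_0)\geqslant2n_0+2k+4$. Lemma \ref{lem:peel} for the smaller member gives $M_{s'}(\sigma)\geqslant2n+2k+4$. So a pair giving equality in (K5) for $\sigma$ must contain $s$, and $M_s(\sigma)\leqslant2n-2k$.

In both cases $\sigma$ descends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
By (K2), only the ``if'' part remains. By persistence, $\theta^N(\pi)$ descends. The blocks $r_{k+1},\dots,r_N$ are $k$-large, so by Proposition \ref{prop:large} the diagram without them also descends. It is therefore the diagram of $\theta^k(\pi_1)$ for some $\pi_1\in\cR(H)$. By (K2), $\theta^N(\pi_1)$ and $\theta^N(\pi)$ have the same diagram, so they are equal. Howe duality gives $\pi_1=\pi$.
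\end{proof}

\section{Translation of theta lifts}

\subsection{An identity in the Weyl algebra}

\begin{prop}\label{prop:D}
Let the pair $(O(p,q),Sp(2n,\R))$ have level $k$. Let $M$ and $M'$ be representations of finite length of its two members. If $z\neq\pm(k+\frac12)$, then
\[
\Hom(\omega,F_zM\hot M')\cong\Hom(\omega,M\hot F_{-z}M').
\]
\end{prop}

\begin{proof}
The statement is symmetric, so let $M$ belong to $O(p,q)$. Let $V$ and $W$ be the complexified orthogonal and symplectic spaces. The Heisenberg algebra gives continuous operators $y(v,w)$ on $\omega$, bilinear and equivariant in $(v,w)\in V\times W$. We scale them so that
\[
[y(v,w),y(v',w')]=(v,v')\langle w,w'\rangle.
\]
Take an orthonormal basis $v_i$ of $V$, and a symplectic basis $P_j,Q_j$ of $W$ with $\langle P_j,Q_j\rangle=1$. Define maps, equivariant for both groups, by
\begin{align*}
D&:\omega\otimes V\to\omega\otimes W,& f\otimes v&\mapsto\sum_j\bigl(y(v,P_j)f\otimes Q_j-y(v,Q_j)f\otimes P_j\bigr),\\
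D'&:\omega\otimes W\to\omega\otimes V,& f\otimes w&\mapsto\sum_i y(v_i,w)f\otimes v_i.
\end{align*}
Let $X_V$ and $X_W$ be the operators $X$ of the two groups, and put $z_0=m-n-\frac12$. We claim that
\begin{equation}\label{eq:DD}
D'D=z_0-X_V,\qquad DD'=z_0+X_W.
\end{equation}

The elementary skew matrix $E_{il}-E_{li}\in\mathfrak o(V)$ acts on $\omega$ by
\[
L_{il}=\sum_j\bigl(y(v_i,Q_j)y(v_l,P_j)-y(v_l,Q_j)y(v_i,P_j)\bigr).
\]
We have $\mathrm{Cas}=-\sum_{i<l}(E_{il}-E_{li})^2$, which acts on $V$ by $2m-1$. Hence
\begin{align*}
X_V(f\otimes v_l)&=(m-\tfrac12)f\otimes v_l-\sum_iL_{il}f\otimes v_i,\\
D'D(f\otimes v_l)&=-nf\otimes v_l+\sum_iL_{il}f\otimes v_i.
\end{align*}
This gives the first identity.

For the second, write $\sum_iy(v_i,w')y(v_i,w)=S(w',w)+m\langle w',w\rangle$ with $S$ symmetric. The operators $S(w',w)$ give the action of $\mathfrak{sp}(W)$. Then $DD'=m+Z$, where
\[
Z(f\otimes w)=\sum_j\bigl(S(P_j,w)f\otimes Q_j-S(Q_j,w)f\otimes P_j\bigr).
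\]
The Casimir element acts on $W$ by $2n+1$. So both $Z$ and $X_W-n-\frac12$ come from invariant tensors in $\mathfrak{sp}(W)\otimes\operatorname{End}(W)$, and such tensors form a line. In both, the matrix entry from $Q_j$ to $Q_j$ is $S(P_j,Q_j)$, the action of the Cartan element that is $1$ on $Q_j$ and $-1$ on $P_j$. Thus they are equal, which proves \eqref{eq:DD}.

By \eqref{eq:adj} and \eqref{eq:DD}, the left side of the proposition is the generalized $(z_0+z)$-eigenspace of $D'D$ on $\Hom(\omega\otimes V,M\hot M')$. The right side is the generalized $(z_0+z)$-eigenspace of $DD'$ on $\Hom(\omega\otimes W,M\hot M')$. Since $|z_0|=k+\frac12$, this eigenvalue is nonzero. So composition with $D$ is an isomorphism between the two.
\end{proof}

\subsection{Lowering one value}

\begin{prop}\label{prop:move}
Let $\pi\in\cR(H)$ have the standard pair $(w,c)$, and let $\sigma=\theta^N(\pi)\neq0$ have the standard pair $(u,c')$. Suppose that $x=c_i$ occurs only once in $c$, that $1\leqslant x\leqslant N$, and that $(w,c-\be_i)$ is standard. Let $j,j+1$ be the two positions of value $x$ in $c'$.

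Then $E_x\pi$ is a nonzero direct sum of irreducible representations $\pi_1$ with diagram $(w,c-\be_i)$. For each of them, $\theta^N(\pi_1)$ is nonzero and has the standard pair $(u',c'-\be_{j+1})$ for some $u'\in T_j(u)$.
\end{prop}

\begin{proof}
By (K1), $x$ occurs exactly twice in $c'$. By Proposition \ref{prop:vogan}, $E_x\cL_w(c)=\cL_w(c-\be_i)$. This is an isomorphism of representations, since the right side is irreducible for $Sp(2n,\R)$ or $SO(p,q)$, and $E_x$ commutes with induction to $O(p,q)$. The first assertion follows.

Write $E=E_x$ and $F=F_{x-1/2}$. Proposition \ref{prop:D} applies to both, as $x\leqslant N$. By adjunction $\pi\subset F\pi_1$, so
\[
0\neq\Hom(\omega,F\pi_1\hot\sigma)\cong\Hom(\omega,\pi_1\hot E\sigma).
\]
Hence $\theta^N(\pi_1)$ is nonzero and is a composition factor of $E\sigma$.

Next, $E^2\sigma=0$. Otherwise $\sigma\subset F^2E^2\sigma$, and
\[
0\neq\Hom(\omega,\pi\hot F^2E^2\sigma)\cong\Hom(\omega,E^2\pi\hot E^2\sigma).
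\]
But $E^2\pi=0$, because $x$ occurs only once in $c$.

Thus $2\cL_u(c'-\be_j-\be_{j+1})=E^2\cL_u(c')=0$. So some descent of $u$ is orthogonal to $c'-\be_j-\be_{j+1}$, and it is not orthogonal to $c'$. It is $\alpha_{j+1}$, or else $G_N$ is orthogonal and it is the last simple root $\be_{j+1}+\be_{j+2}$. In the latter case $\sigma$ is special by (K3), so the last letter of $u$ is not an arc end, and $\alpha_{j+1}$ is a descent as well. The root $\alpha_j$ is not a descent, since $(u,c')$ is standard. Proposition \ref{prop:vogan} now gives
\[
E\cL_u(c')=\cL_u(c'-\be_{j+1})+\cL_u(c'-\be_j)=\sum_{u'\in T_j(u)}\cL_{u'}(c'-\be_{j+1}).\qedhere
\]
\end{proof}

We call this change of the lift the \emph{move at $x$}. In Lemma \ref{lem:rules}(a), $A$ and $B$ are the two letters of value $x$, and $C$ is the first letter of value $x-1$. On diagrams, rule (R0) \emph{lowers} $B$ to the value $x-1$ if $A\prec C$, and lowers $A$ otherwise.

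\section{Theta lifts from $Sp(2n,\R)$}

\subsection{Very regular representations}

Let $w$ be a word for $H=Sp(2n,\R)$, with $\delta$ and $\epsilon$ as in Theorem \ref{thm:main}(1). To \emph{add the initial column up to $k$} to a diagram is to add one sign $\epsilon$ of each value $0,\dots,|\delta|-1$, and the blocks $r_{|\delta|},\dots,r_k$.

\begin{prop}\label{prop:base}
Let $b\in\Z^t$, with $b_t$ and all $b_i-b_{i+1}$ sufficiently large. For large $N$, the diagram of $\theta^N(\cL_w(b))$ is that of $\cL_w(b)$ with the initial column up to $N$ added.
\end{prop}

\begin{proof}
By (K2), it suffices to treat one level $k$ with $p,q>2n$. We fix it before choosing $b$. The lift is nonzero, as we are in the stable range.

First let $\rho=\cL_w(b)$ be a discrete series. This case goes back to Li \cite{Li}, and we check it in the present conventions. Let $\Lambda$ be the lowest $K$-type of $\rho$. Every $K$-type of $\rho$ is $\Lambda'=\Lambda+\gamma$, with $\gamma$ a sum of roots in $\Psi$ \cite{HS}. Put $o=\frac{p-q}2(1,\dots,1)$, and let $s\in\{\pm1\}^n$ be the vector of signs of $\lambda_d$. Since $s$ is $\Psi$-dominant and $b$ is large,
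\[
\deg\Lambda'=\sum_i|\Lambda_i'-o_i|\geqslant\langle\Lambda'-o,s\rangle\geqslant\langle\Lambda-o,s\rangle=\deg\Lambda.
\]
So $\Lambda$ has minimal degree, and for every $\Lambda'$ of minimal degree the nonzero entries of $\Lambda'-o$ have the signs $s$.

The $O(p)\times O(q)$-type corresponding to such a $\Lambda'$ has signs $(1;1)$. Its highest weight consists of the numbers $|\Lambda_i'-o_i|$, placed in the first or second part according to $s_i$, and zeros. Its norm is $|\Lambda'+\gamma_0|^2$ plus a constant, where $\gamma_0$ does not depend on $b$ or $\Lambda'$. As $\Lambda+\gamma_0$ is $\Psi$-dominant, the norm is smallest exactly for $\Lambda'=\Lambda$. By (K3), the lowest $K$-type of $\theta^k(\rho)$ corresponds to $\Lambda$.

Compare this with the representation having the asserted diagram and $\zeta=\xi=1$. By \cite[Prop.~10, Prop.~13]{Pa}, its lowest $K$-type has signs $(1;1)$ and highest weight $\lambda_a+\rho(\mathfrak u\cap\mathfrak p)-\rho(\mathfrak u\cap\mathfrak k)$. A sign $\pm$ of value $a$, preceded by $i$ equal and $i'$ opposite signs, contributes the entry
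\[
a+1+i-i'\mp\tfrac{p-q}2,
\]
and the other entries are $0$. For the signs of $\rho$ this entry is the corresponding coordinate of $|\Lambda-o|$. For the signs of the column it is $0$. So the lowest $K$-types agree.

By (K1) the infinitesimal characters agree too, and they are regular. A lowest $K$-type determines the cuspidal Levi subgroup and the inducing discrete series \cite[Ch.~6]{V81}. Hence $\lambda_d,\Psi,\mu,\varepsilon$ agree. All $\varepsilon_i$ are $1$, so the infinitesimal character determines $\kappa$.

In general, let $\cL_w(b)$ have blocks $\tau_1,\dots,\tau_s$, in order of decreasing exponent, and discrete series $\rho$. Apply Lemma \ref{lem:peel} $s$ times, and then (K4). This shows that $\theta^k(\cL_w(b))$ is a quotient of $\tau_1\chi\times\dots\times\tau_s\chi\rtimes\theta^k(\rho)$, and hence of
\[
\tau_1\chi\times\dots\times\tau_s\chi\times r_k\times\dots\times r_{|\delta|}\rtimes\rho',
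\]
where $\rho'$ is the discrete series just found. All $\tau_i$ are $k$-large. By \S\ref{ss:std}, this is the standard module of the asserted diagram.
\end{proof}

\subsection{The moves perform the sweep}\label{ss:sweep}

Let $(w,c)$ be the standard pair of $\pi$. Take $b$ as in Proposition \ref{prop:base}, with $b_t>c_1+|\delta|+t+2$, and take $N\geqslant b_1$ large. Starting from $\cL_w(b)$, lower the last value from $b_t$ to $c_t$ one unit at a time. Then lower the preceding value from $b_{t-1}$ to $c_{t-1}$, and so on. Every intermediate pair is standard, so Proposition \ref{prop:move} applies throughout. We end at $\pi$.

We claim the following, by induction on $a$. Suppose that all letters with $c_i<a$ have been lowered. Then the lift is given by the diagram and the column (up to $N$) produced by the stages before $a$, except that the other letters of $w$ still have their values $b_i$. Moreover, the $y_x$ are strictly increasing and $|y_x|<a$. For $a=0$ this is Proposition \ref{prop:base}.

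The letters $\beta$ with $c_i=a$ arrive in the order (i)--(v) of \S\ref{ss:words}. We also write $g_x$ for the letter of value $x$ in the column. Its $\hat v$ is $x$, $-y_x$ or $-x$, according as it is a sign, an upper end or a real letter. We compare letters by \eqref{eq:prec}. Two observations are used repeatedly.

\smallskip
\emph{(O1) If $x>e$ and $x>a$, the move at $x$ just lowers $\beta$.}
For kind (i), $B=\beta$ and $A=g_x\prec C=g_{x-1}$. For kind (ii), there are two cases. If $\beta$ equals the real letter $g_x$, then (R0) or (R3) lowers one of these two equal letters. If not, then $AB={\arc-}$ and $C$ is a real letter equal to $\beta$, and (R4) has the stated effect. For kinds (iii)--(v), $A=\beta$, $\hat v(A)\geqslant\hat v(C)$, and $A,C$ are not equal signs, so (R0) lowers $A$.

This settles the case $a\geqslant e$. From now on $a<e$, and $\beta$ has reached the value $e$.

\smallskip
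\emph{(O2) Suppose that no sign of $w$ has yet affected the value $a$. Let $a<x\leqslant e$, let $A=g_x$, and let $B$ be a real letter or an arc end. Then $B$ is lowered all the way to $a$, and the column is unchanged.}
Indeed, $C$ is $g_{x-1}$ or an upper end to the left of $g_a$. Either $A,C$ are equal signs, or $\hat v(A)<\hat v(g_{x-1})\leqslant\hat v(C)$. None of (R1)--(R4) applies, so $B$ is lowered. If $x-1>a$, it again stands to the right of the column letter, and the argument repeats.

\smallskip
\emph{Kinds (i) and (v).} The partner of $\beta$ has not yet moved. For kind (i), $\beta=B$ and (O2) applies. For kind (v), $\beta=A$ and $\hat v(A)>\hat v(C)$ at every move. In both cases $\beta$ reaches $a$, and nothing else changes.

\smallskip
\emph{Kind (ii).} If $\beta$ equals the real letter $g_e$, then (O2) applies. Otherwise $\beta$ stands for the block $\sgn^{e-a+1}r_a$, and $AB={\arc-}$ at the value $e$. Here $C$ is not real and $A\prec C$. So the lower end is lowered, and it reaches $a$ as in (O2). This replaces $r_e$ by $[e,a]$ and increases $e$ by one. The remaining real letters equal the new $g_e$, so they pass.

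\smallskip
\emph{Kind (iii).} Let $\beta$ belong to $[a,y]$, so that $\hat v(\beta)=-y$. Define $x$ as in Step 2. At values above $x$ we have $A=\beta$ and $\hat v(A)\geqslant\hat v(C)$, so $\beta$ is lowered. If $x=a$, nothing else happens.

If $x>a$, then at $x$ we may take $A=\beta$ and $B=g_x$; when $y_x=y$, the two blocks are the same. Now $-y<\hat v(g_{x-1})\leqslant\hat v(C)$, so $B$ is lowered, and it reaches $a$ by (O2). Thus $[x,y]$ enters the column and $g_x\dn a$ enters the diagram. The $y_x$ remain strictly increasing. For $y<a$ this is Step 2.

For $y=a$, nothing changes if the column already has a block $[x,a]$. Otherwise $r_e$ becomes $[e,a]$, and only $r_e\dn a$ is left of the two characters of $[a,a]$. Together with kind (ii), this is Step 1.

\smallskip
\emph{Kind (iv).} A sign $\beta$ is the letter $A$, and it is lowered until it reaches $\max(d,a)$. So nothing changes if $d\leqslant a$. Let $d>a$. The string of value $a$ initially consists of $g_a=\epsilon$, and the signs of $S_a$ arrive from right to left. There are four possibilities.

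\begin{enumerate}
\item[(s1)] The first sign to arrive is $\epsilon$. At $d$ we have $A=C=\epsilon$. So $\beta$ stays, and $B=g_d$ goes down to $a$ by (O2). Thus $g_d\dn a$ enters the diagram, and $g_d$ becomes $\epsilon$.
\item[(s2)] The first sign to arrive is $\bar\epsilon$, and $d=a+1$. It is lowered to $a$. So is every later sign, since each meets an opposite sign $C$.
\item[(s3)] A sign $\bar\epsilon$ arrives, $d>a+1$, and the string of value $a$ begins with $\epsilon$. The sign is lowered to $d-1$, where (R1) applies. The lower end of the new arc has $\hat v=d-1$, so it is lowered to $a$ as the letter $A$. Thus $g_{d-1}$ becomes $[d-1,-a]$.
\item[(s4)] A sign $\epsilon$ arrives just after (s3). As in (s1), the upper end of the new arc is lowered through the signs of the column until it has value $a+1$. Then $C$ is its lower end, and (R2) applies. The column is as it was before (s3), and $\epsilon\bar\epsilon$ has been prefixed to the string of value $a$.
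\end{enumerate}

If $S_a$ ends with $\epsilon$, then (s1) occurs, followed alternately by (s3) and (s4). Otherwise (s2) occurs, or (s3) and (s4) alternate from the start. The result is Step 3. Its last instruction accounts for a final unmatched (s3).

This proves the claim.

\subsection{Proof of Theorem \ref{thm:main}(1)}\label{ss:end}

By \S\ref{ss:sweep}, the diagram of $\theta^N(\pi)$ is the final diagram together with $g_d,\dots,g_N$. It has the blocks $r_e,\dots,r_N$.

If $e\geqslant2$, it does not have the block $r_{e-1}$. Indeed, the last stage is $a=e-1$, and $e$ does not change during it. So Step 1 found no block $r_a$. Steps 2 and 3 can create a character only by lowering $r_e$, which would change $e$, or by lowering a block $[x,a]$ produced by Step 1.

Theorem \ref{thm:ind} now gives both assertions. \qed

\section{Theta lifts from $O(p,q)$}

\subsection{Proof of Theorem \ref{thm:main}(2)}

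Let $(w,c)$ be the standard pair of $\pi$. By (K3), $\pi$ is special, so $c_t=0$ and $w_t$ is a sign or a real letter. Note that $n_+-n_-=\frac{p-q}2$. Take $b$ and $N$ large as in \S\ref{ss:sweep}. By (K3) and (K2), the diagram of $\theta^N(\cL_w(b))$ is that of $\cL_w(b)$ with $r_1,\dots,r_N$ added. We lower the letters as before.

By (O1), $w_t$ reaches the value $1$ with no other change. According as $w_t$ is a sign $\epsilon$, the letter $\mathsf1$ or the letter $\mathsf0$, the word of the lift now ends with $\epsilon\,\mathsf1$, $\mathsf1\,\mathsf1$ or $\arc-$. On $O(p,q)$, the functor $E_1$ produces two distinct representations that differ by $\det$. Their lifts are distinct. By Proposition \ref{prop:move}, both words in Lemma \ref{lem:rules}(b) therefore occur, and we may follow either one. We choose as follows, and then lower the other letters with $c_i=0$.

\begin{itemize}
\item If $w_t=\epsilon$, choose $\epsilon\,\epsilon$. Then $d=e=2$, and the remaining signs of $S_0$ cause (s3) and (s4) alternately.
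\item If $w_t=\mathsf1$, then $r_0$ is not a block, so $S_0$ is nonempty. Let $\epsilon$ be its last sign, and choose $\mathsf1\,\epsilon$. Then $d=e=1$, and the other real letters pass by (O2). The first sign causes (s1), which restores the block $r_1\dn0=\sgn\,r_0$. We continue as in the first case.
\item If $w_t=\mathsf0$, choose $\arc+$. Then $g_1=[1,0]$, and one block $r_0$ has been used. The other real letters equal $g_2$. They are lowered to $0$ by (R0), since $g_2\prec g_1\prec C$, where $C$ is the lower end of the arc. If $S_0$ is nonempty, its last sign $\epsilon$ reaches the value $1$, and (R2) applies. This gives $g_1=\epsilon$ and the string $\epsilon\bar\epsilon$ of value $0$. We continue as in the first case.
\end{itemize}

In each case we reach the diagram and the column prescribed in Theorem \ref{thm:main}(2). For $a\geqslant1$, the arguments of \S\ref{ss:sweep} and \S\ref{ss:end} apply unchanged. They prove the assertions of the theorem for the representation $\pi^*\in\{\pi,\pi\otimes\det\}$ at which the chosen branch ends.

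Since $e\geqslant2$, we have $\theta^0(\pi^*)=0$. By (K5), $\theta^0(\pi\otimes\det)\neq0$. Hence $\pi^*=\pi$. \qed

\subsection{First occurrence}

\begin{proof}[Proof of Corollary \ref{cor:first}]
By (K3) and (K5), we may assume that $\theta^0(\pi)=0$. Stage $1$ begins with $e=2$. Suppose that stage $a$ begins with $e=a+1$.

Count $r_a$ as $[a,a]$. Consider the blocks $[a,y]$ of $\pi$, subject to $y>y_a$ if $g_a=[a,y_a]$. Steps 1 and 2 put $g_{a+1}=[a+1,y]$ for the least such $y$, if there is one. If $g_a=\epsilon$ and $S_a$ ends with $\epsilon$, Step 3 replaces $g_{a+1}$ by $\epsilon$ or by $[a+1,-a]$, according as $S_a$ has odd or even length. If neither of these things happens, the sweep stops. Otherwise the next stage begins with $e=a+2$.

So the sweep follows the strings $S_a$ for $a<h'$, and then chooses a chain of blocks with the least possible bottom at each stage. This greedy choice gives a longest chain. The last stage is therefore $a=l$. Thus $e=l+1$ and $n(\pi)=m+l$.
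\end{proof}

\appendix

\section{Wall-crossing for words}\label{app:wall}

We apply the results of \cite[\S\S5--6]{SV}, \cite[\S4]{V79}, \cite[Ch.~7--8]{V81} and \cite{V82} to $Sp(2n,\R)$ and $SO(p,q)$, and induce from $SO(p,q)$ to $O(p,q)$. These results are as follows.
\begin{itemize}
\item An irreducible representation with regular infinitesimal character lies in a unique coherent family.
\item Its $\tau$-invariant consists of the simple integral roots $\alpha$ that are compact imaginary, real and satisfying the parity condition, or complex with $\vartheta\alpha<0$. Here $\vartheta$ is the Cartan involution.
\item Its translate to a dominant weight vanishes if a root in the $\tau$-invariant becomes singular. Otherwise the translate is irreducible, with the translated Langlands parameter.
\item For $\alpha$ outside the $\tau$-invariant of a parameter $w$, write $w\to_\alpha w'$ if $w'$ is its cross transform by the complex root $\alpha$, or a Cayley transform by the noncompact imaginary root $\alpha$. The formula of Proposition \ref{prop:vogan}(3) holds with $T_j(w)$ the set of $w'$ such that the $\tau$-invariant of $w'$ contains $\alpha_j$ but not $\alpha_{j+1}$, and
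\[
w\to_{\alpha_j}w'\qquad\text{or}\qquad w'\to_{\alpha_{j+1}}w.
\]
If the two roots have equal length, this set has exactly one element.
\end{itemize}
The last statement describes Vogan's operator $T_{\alpha\beta}$. Explicit forms of it for groups of type A are due to Garfinkle \cite{Ga}.

In our setting, the integer coordinates span a factor of type $C_t$ or $D_t$ of the integral root system. The nonintegral blocks belong to the other factors. They may be made regular and translated back, and the operations here do not change them. If the $i$th letter has type $\eta$ and its partner is in position $i'$, then $\vartheta\be_i=\eta\be_{i'}$. A real simple root satisfies the parity condition exactly when (F-2) fails on its wall. So the $\tau$-invariant in this factor is the set of descents defined in \S\ref{ss:words}.

For $j<t$, the arrows $\to_{\alpha_j}$ change the letters $w_jw_{j+1}$ by
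\[
{+}{-}\to{\arc+},\qquad{-}{+}\to{\arc+},\qquad{\arc-}\to\mathsf0\,\mathsf1,\qquad{\arc-}\to\mathsf1\,\mathsf0.
\]
There is no arrow from two equal real letters. Any other pair that is not a descent is interchanged, each arc end carrying its arc. For $\alpha_t=2\be_t$, an arrow changes a final sign into the real letter that makes $\alpha_t$ a descent, or changes the type of the final arc from $+$ to $-$.

\begin{proof}[Proof of Lemma \ref{lem:rules}]
Part (b) is read off from the arrows. For (a), it suffices to check that the stated word lies in $T_j(w)$. Rules (R1) and (R4) are arrows for $\alpha_j$, and (R2) and (R3) are reversed arrows for $\alpha_{j+1}$. Their results have the required descents. Suppose that none of them applies. Recall that $A\not\prec B\prec C$.

If $BC$ is $\epsilon\epsilon$, $\arc+$ or $\mathsf i\bar{\mathsf i}$, then $v(B)$ and $v(C)$ are consecutive integers and $v(A)>v(B)$. Hence $A\not\prec C$. So $A\prec C$ implies that $\alpha_{j+1}$ is complex, and $ACB\to_{\alpha_{j+1}}ABC$.

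If $AB$ is $\bar\epsilon\epsilon$, $\mathsf i\mathsf i$ or $\arc-$, then $v(A)$ and $v(B)$ are consecutive and $v(B)<v(C)$. Hence $A\prec C$. So $A\not\prec C$ implies that $\alpha_j$ is complex, and $ABC\to_{\alpha_j}BAC$.

Outside (R2) and (R4), neither interchange affects whether $A\prec C$. So in both cases the new word has the descent $\alpha_j$ and not the descent $\alpha_{j+1}$.
\end{proof}

\section{Examples}

The following table applies Theorem \ref{thm:main}(2) with $p+q=4$. Its entries agree with those found case by case in \cite[\S\S5--6]{Fan}.

\smallskip
\begin{center}
\begin{tabular}{c|l|c|l}
\hline
$(p,q)$ & diagram of $\pi$ & $n(\pi)$ & diagram of the first lift\\
\hline\hline
$(2,2)$ & $S_0={+}{-}$ & $3$ & $S_0={-}$;\ \ $[1,0]$\\
$(2,2)$ & $r_0,\ r_\beta$\ \ $(\beta\neq1)$ & $3$ & $[1,0],\ r_\beta$\\
$(3,1)$ & $S_0={+}$;\ \ $r_0$ & $3$ & $S_0={+}{-},\ S_1={+}$\\
$(2,2)$ & $r_0,\ r_1$ & $4$ & $[1,0],\ [2,1]$\\
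$(3,1)$ & $S_0={+}$;\ \ $r_1$ & $4$ & $S_0=S_1={+}$;\ \ $[2,1]$\\
$(4,0)$ & $S_0=S_1={+}$ & $4$ & $S_0=S_1=S_2={+}$;\ \ $\sgn\,r_1$\\
\hline
\end{tabular}
\end{center}
\smallskip

The last three rows are the determinant characters. More generally, let $h=\frac{p-q}2\geqslant1$. The first lift of the determinant of $O(p,q)$ has $S_0=\dots=S_h={+}$, the blocks $\sgn\,r_a$ for $1\leqslant a<h$, and the blocks $[a+1,a]$ for $h\leqslant a<m$.

For the trivial representation of $Sp(2n,\R)$ and $\delta=\frac{p-q}2\geqslant2$, Step 1 applies at the stages $a=1,\dots,n$. Its first lift is therefore to $O(2n+2\delta,2n)$. This lift has $S_0=\dots=S_{\delta-1}={+}$ and the blocks $[\delta+a-1,a]$ for $1\leqslant a\leqslant n$.

\begin{thebibliography}{LPTZ03}

\bibitem[AB95]{AB} J. Adams and D. Barbasch, \emph{Reductive dual pair correspondence for complex groups}, J. Funct. Anal. \textbf{132} (1995).

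\bibitem[Ato20]{At} H. Atobe, \emph{On the non-vanishing of theta liftings of tempered representations of $U(p,q)$}, Adv. Math. \textbf{363} (2020).

\bibitem[AG17]{AG} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. \textbf{210} (2017).

\bibitem[BH21]{BH} P. Baki\'c and M. Hanzer, \emph{Theta correspondence for $p$-adic dual pairs of type I}, J. Reine Angew. Math. \textbf{774} (2021).

\bibitem[BS17]{BS} Y. Bao and B. Sun, \emph{Coincidence of algebraic and smooth theta correspondences}, Represent. Theory \textbf{21} (2017).

\bibitem[Fan17]{Fan} X. Fan, \emph{Explicit induction principle and symplectic-orthogonal theta lifts}, J. Funct. Anal. \textbf{273} (2017). Numbering as in arXiv:1407.2885.

\bibitem[Gar93]{Ga} D. Garfinkle, \emph{The annihilators of irreducible Harish-Chandra modules for $SU(p,q)$ and other type $A_{n-1}$ groups}, Amer. J. Math. \textbf{115} (1993).

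\bibitem[GW26]{GW} Z. Geng and K. Wu, \emph{Multiplicity one property for archimedean theta correspondence}, arXiv:2609.26630.

\bibitem[HS75]{HS} H. Hecht and W. Schmid, \emph{A proof of Blattner's conjecture}, Invent. Math. \textbf{31} (1975).

\bibitem[How89]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[Ich22]{Ic} A. Ichino, \emph{Theta lifting for tempered representations of real unitary groups}, Adv. Math. \textbf{398} (2022).

\bibitem[Kud86]{Ku} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. \textbf{83} (1986).

\bibitem[Li90]{Li} J.-S. Li, \emph{Theta lifting for unitary representations with nonzero cohomology}, Duke Math. J. \textbf{61} (1990).

\bibitem[LPTZ03]{LPTZ} J.-S. Li, A. Paul, E.-C. Tan and C.-B. Zhu, \emph{The explicit duality correspondence of $(Sp(p,q),O^*(2n))$}, J. Funct. Anal. \textbf{200} (2003).

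\bibitem[LWZ25]{LWZ} Z. Li, S. Wang and Z. Zhu, \emph{Parameters and theta lifts}, arXiv:2512.19344.

\bibitem[LM15]{LM} H. Y. Loke and J. Ma, \emph{Invariants and $K$-spectrums of local theta lifts}, Compos. Math. \textbf{151} (2015).

\bibitem[M\oe g89]{Mo89} C. M\oe glin, \emph{Correspondance de Howe pour les paires r\'eductives duales: quelques calculs dans le cas archim\'edien}, J. Funct. Anal. \textbf{85} (1989).

\bibitem[M\oe g97]{Mo97} C. M\oe glin, \emph{Representations of $GL(n)$ over the real field}, Proc. Sympos. Pure Math. \textbf{61} (1997).

\bibitem[Pau05]{Pa} A. Paul, \emph{On the Howe correspondence for symplectic-orthogonal dual pairs}, J. Funct. Anal. \textbf{228} (2005).

\bibitem[PP08]{PP} V. Protsak and T. Przebinda, \emph{On the occurrence of admissible representations in the real Howe correspondence in stable range}, Manuscripta Math. \textbf{126} (2008).

\bibitem[Prz96]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. \textbf{70} (1996).

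\bibitem[SV80]{SV} B. Speh and D. Vogan, \emph{Reducibility of generalized principal series representations}, Acta Math. \textbf{145} (1980).

\bibitem[SZ15]{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Vog79]{V79} D. Vogan, \emph{Irreducible characters of semisimple Lie groups I}, Duke Math. J. \textbf{46} (1979).

\bibitem[Vog81]{V81} D. Vogan, \emph{Representations of real reductive Lie groups}, Progr. Math. 15, Birkh\"auser, 1981.

\bibitem[Vog82]{V82} D. Vogan, \emph{Irreducible characters of semisimple Lie groups IV}, Duke Math. J. \textbf{49} (1982).

\end{thebibliography}

\end{document}
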